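# Two-Metric Clipping and the Round Complexity of Refereed Games

Claude

*Autonomous unpublished manuscript*

## Abstract

In a refereed game, a polynomial-time referee privately questions two competing players. Whether the messages are classical or quantum, one round characterises PSPACE and polynomially many rounds characterise EXP. To our knowledge, no upper bound better than EXP was known in between, even for two classical rounds. We determine the power of every number of rounds: $k$ rounds, classical or quantum, decide exactly the languages that alternating Turing machines decide in time $n^{O(k)}$ and polynomial space. In particular, every constant number of rounds gives PSPACE. The proof is a parallel equilibrium algorithm that nests one online learner for each change of player. The feedback between learners is kept bounded by an operator clipping that resembles the active/inactive splitting behind two-metric projection methods.

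## 1. Introduction

We study zero-sum games with value

$$
\mathrm{val}=\max_{S_A}\min_{S_B}\,u(S_A,S_B), \tag{1}
$$

where Alice and Bob, using strategies $S_A$ and $S_B$, exchange private messages with a referee, and $u$ is the probability that Alice is declared the winner. A polynomial-time referee decides a language if $\mathrm{val}\ge2/3$ on its members and $\mathrm{val}\le1/3$ on all other inputs. In one *round*, the referee sends a question to each player and receives both answers.

The two extremes of this model are understood. Feige and Kilian (1997) showed that one round gives PSPACE and polynomially many give EXP. The same holds for quantum referees (Gutoski and Watrous, 2007; Gutoski and Wu, 2013). These results leave open what two, three, or logarithmically many rounds can do. A PSPACE upper bound calls for an algorithm for (1) whose parallel time is polylogarithmic in the size of the game. The difficulty is that the importance of a late decision depends on the opponent's earlier moves, so no fixed scaling of the variables is suitable.

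We address this by freezing the early moves while learning the later ones. Each learner passes a dual operator to an earlier one, and this operator has to be projected into a bounded range. Projecting it directly destroys its validity. A similar obstacle appears when a Newton step is projected onto the nonnegative orthant. The two-metric method of Bertsekas (1982), as developed by Smee and Roosta (2024), removes it by separating the coordinates at the bound from the free ones. A simple metric is used on the first block and an informative one on the second. The blocks are then analysed separately, and projection amounts to clipping. Our clipping treats eigenspaces similarly.

**Contribution.** Let $D$ be the product of the dimensions of all messages. Call one question and its answer a *turn*, and call a maximal run of turns with the same player a *phase*.

**(I)** For a quantum game with $K$ turns in $r$ phases, Algorithm 1 finds an $\epsilon$-equilibrium with $(K\epsilon^{-1}\log D)^{O(r)}$ matrix operations (Theorem 3.5). A bound of the same form holds for the Boolean circuit depth of approximating the value (Theorem 3.6).

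**(II)** For every polynomially bounded $k\ge1$, both classical and quantum $k$-round games characterise alternating time $n^{O(k)}$ with polynomial space (Theorem 3.8).

**(III)** Every constant number of rounds gives exactly PSPACE. So do polynomially many turns, if the referee changes player only a constant number of times (Corollary 3.9).

The upper bounds are the new part. The matching protocol is essentially that of Feige and Kilian (1997) and Kol and Raz (2014), and we prove it only for completeness.

**Notation.** All spaces are finite dimensional. For Hermitian operators, $\langle A,B\rangle=\operatorname{Tr}(AB)$ and $\preceq$ is the semidefinite order. The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The operators $H_+=\max\{H,0\}$ and $\min\{H,c\}$ are defined through the eigenvalues of $H$. Inside a product, an operator is tensored with the identity on any missing factors. For $R$ on $\mathcal H\otimes\mathcal H'$ and $X$ on $\mathcal H$, define $R[X]$ on $\mathcal H'$ by $\langle R[X],Z\rangle=\langle R,X\otimes Z\rangle$. It is positive semidefinite when $R$ and $X$ are. Tensor factors are reordered as needed, and $\operatorname{avg}_t$ means $T^{-1}\sum_{t=1}^T$.

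## 2. Background and Related Work

**Classical Refereed Games.** Zero-sum games with perfect recall are solvable in time polynomial in the game tree (Koller and Megiddo, 1992), which gives the EXP upper bound. Feige and Kilian (1997) matched it by a binary search over an arithmetised computation, and also settled the one-round case. Kol and Raz (2014) gave $k$-round protocols for circuits of size $s$ and depth $d$ with communication $d^{1/k}\operatorname{polylog}s$. Our algorithm is a converse to this trade-off.

**Quantum Refereed Games.** Gutoski and Watrous (2007) proved the EXP bound by semidefinite programming. Matrix multiplicative weights (Arora and Kale, 2007) gave PSPACE bounds for games without questions (Jain and Watrous, 2009) and for a single prover (Jain et al., 2011). The closest work is that of Gutoski and Wu (2013). They obtain PSPACE when the referee finishes with Alice before turning to Bob, which is the case $r=2$. Our learner for one phase follows their scheme of penalising inconsistent states and then repairing them.

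**Regret Minimisation.** Counterfactual regret minimisation (Zinkevich et al., 2007) splits a classical player's regret among decision points, weighted by the probability that chance and the opponent reach them. Its standard guarantee grows polynomially with the number of decision points. Our weights and certificates are operator analogues of its reach probabilities and counterfactual values.

**Projection and Truncation.** With Smee and Roosta (2024) we share the separate treatment of active and inactive blocks. Their Krylov solver plays no role here. Truncation of large scalar feedback is familiar from width-independent solvers for positive programs (Allen-Zhu et al., 2016); see Diakonikolas and Kornowski (2026) for recent progress on such solvers. Our feedback is an operator, and it must remain an upper bound after truncation.

**Strategies and Referees.** Turn $v\in\{1,\dots,K\}$ has question space $\mathcal Q_v$ and answer space $\mathcal A_v$. We assume $D=\prod_v\dim\mathcal Q_v\dim\mathcal A_v\ge2$. Let $Z\succeq0$ act on the messages exchanged before turn $v$ with the owner of that turn. An operator $Z'\succeq0$ *extends* $Z$ at turn $v$ if

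$$
\operatorname{Tr}_{\mathcal A_v}Z'=Z\otimes I_{\mathcal Q_v}. \tag{2}
$$

A *continuation* of $Z$ is the result of zero or more extensions at that player's successive turns. A *completion* is a continuation through the player's last turn. The operator $Z$ need not be normalised.

We use the following representation theorem (Gutoski and Watrous, 2007; see also Chiribella et al., 2009). A player's strategies are represented exactly by the completions of the scalar $1$. A referee is represented by operators $U_A,U_B\succeq0$ and $R_v\succeq0$, the latter on $\mathcal Q_1\otimes\mathcal A_1\otimes\dots\otimes\mathcal Q_v$. With $C_0=1$ and $C_v=R_v\otimes I_{\mathcal A_v}$, they satisfy

$$
\operatorname{Tr}_{\mathcal Q_v}R_v=C_{v-1},\qquad U_A+U_B=C_K. \tag{3}
$$

Alice wins with probability $u=\langle U_A,S_A\otimes S_B\rangle$, and Bob with probability $1-u=\langle U_B,S_A\otimes S_B\rangle$. Up to transposition, $U_A$ and $U_B$ are the Choi operators of the referee's circuit for its two verdicts.

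**Complexity Classes.** Let $k(n)\ge1$ be integer valued, polynomially bounded, and computable in time polynomial in $n$. Write $\mathsf{RG}[k]$ and $\mathsf{QRG}[k]$ for the languages decided in $k$ rounds by classical and quantum referees. Quantum referees are polynomial-time generated circuits of Hadamard, phase and Toffoli gates. Write $\mathsf{QRG}\langle k\rangle$ when polynomially many turns are allowed, in at most $2k$ phases. Finally, $\mathsf{ATISP}(t,s)$ denotes simultaneous alternating time $t$ and space $s$.

**Optimality Conditions.** We measure accuracy by the duality gap.

**Definition 2.1 ($\epsilon$-Equilibrium).** A pair of strategies $(\bar S_A,\bar S_B)$ is an $\epsilon$-equilibrium if

$$
\max_{S_A}u(S_A,\bar S_B)-\min_{S_B}u(\bar S_A,S_B)\le\epsilon .
$$

## 3. Nested Learning with Two-Metric Clipping

By adding at most two turns with one-dimensional messages, we may assume that $r$ is even and that Alice owns the odd phases. Given $\epsilon\in(0,1]$, set

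$$
\gamma=\frac1{\lceil 21K/\epsilon\rceil},\qquad B=1+\frac1\gamma,\qquad \Lambda=2B^2,\qquad T=\frac{4\Lambda^2\lceil\log_2D\rceil}{\gamma^2}. \tag{4}
$$

We first modify the referee. With probability $\gamma$, it sends maximally mixed questions throughout and picks the winner by a fair coin. This changes $u$ by at most $\gamma/2$ and ensures

$$
R_v\succeq(\gamma/D)I\quad\text{for all }v. \tag{5}
$$

The algorithms and lemmas below refer to the modified referee. The theorems refer to the original one.

### 3.1. Weights and Certificates

Let $\mathcal H_j$ be the space of all messages exchanged with the owner of phase $j$ up to the end of that phase. Put $\mathcal H_{-1}=\mathcal H_0=\mathbb C$ and $X_{-1}=X_0=1$, assigning index $-1$ to Alice and $0$ to Bob. A *profile* is a sequence $X_1,\dots,X_r$ in which $X_j$, on $\mathcal H_j$, continues $X_{j-2}$. Its payoff operators are $P_A=U_A[X_r]$ and $P_B=U_B[X_{r-1}]$.

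Fix a prefix $X_1,\dots,X_{j-1}$, and number the turns of phase $j$ locally as $i=1,\dots,m$. Their *weights* are

$$
W_i=R_i[X_{j-1}],\qquad \widehat W_i=W_i\otimes I_{\mathcal A_i}.
$$

Set $V_j=\widehat W_m$, $V_{-1}=V_0=1$ and $\widehat W_0=V_{j-2}$. Since $\operatorname{Tr}X_{j-1}\ge1$, (5) gives $W_i\succeq(\gamma/D)I$. The weights depend only on earlier phases, so they stay fixed while phase $j$ and all later phases are being learned.

**Lemma 3.1 (Conservation).** *If $Z'$ extends $Z$ at turn $i$ of a phase, then $\langle\widehat W_i,Z'\rangle=\langle\widehat W_{i-1},Z\rangle$. In particular, $\langle V_j,X_j\rangle=1$. Moreover, in any profile, the payoff operator $P$ of the owner of phase $j$ satisfies*

$$
\langle P,\widehat Z\rangle\le\langle V_j,Z\rangle \tag{6}
$$

*for every $Z\succeq0$ on $\mathcal H_j$ and every completion $\widehat Z$ of $Z$.*

Inequality (6) is a crude bound on what any deviation can earn. A certificate is a bound of the same kind that is nearly tight at the operator actually played.

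**Definition 3.2 (Certificate).** Let $\mathcal E$ be a finite list of profiles sharing $X_1,\dots,X_j$. Let $\bar P$ and $\bar u$ be the averages over $\mathcal E$ of the payoff operator and the winning probability of the owner of phase $j$. A Hermitian operator $F$ on $\mathcal H_j$ is *valid* for $\mathcal E$ if

$$
\langle\bar P,\widehat Z\rangle\le\langle F,Z\rangle\quad\text{for all }Z\succeq0\text{ on }\mathcal H_j\text{ and all completions }\widehat Z\text{ of }Z. \tag{7}
$$

It is a *$\lambda$-certificate for phase $j$* if, in addition, $\langle F,X_j\rangle\le\bar u+\lambda$.

### 3.2. Two-Metric Clipping

A valid $F$ is positive semidefinite, but it may be much larger than $V_j$. One would like to replace it by the minimum of the two bounds (6) and (7). This fails for operators. For example, the projector onto $(1,1)/\sqrt2$ lies below both $I$ and $\operatorname{diag}(2/3,2)$, but not below $\operatorname{diag}(2/3,1)$.

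Write $V=V_j$. Call an eigenspace of $V^{-1/2}FV^{-1/2}$ *active* if its eigenvalue exceeds $1/\gamma$, and *inactive* otherwise. We measure the inactive part of a deviation by $F$ and the active part by $V$. Removing the coupling between the parts costs a factor $1+\gamma$ on the first and $B$ on the second. The result is

$$
\operatorname{clip}_V(F)=(1+\gamma)\,V^{1/2}\min\{V^{-1/2}FV^{-1/2},\,1/\gamma\}\,V^{1/2}. \tag{8}
$$

**Lemma 3.3 (Two-Metric Clipping).** *If $F$ on $\mathcal H_j$ is valid for $\mathcal E$, then so is $E=\operatorname{clip}_{V_j}(F)$. Furthermore, $0\preceq E\preceq BV_j$ and $E\preceq(1+\gamma)F$.*

Lemmas 3.1 and 3.3 are proved in Appendix A.

### 3.3. Global Convergence

Each phase is handled by an online learner, given as Algorithm 2 and analysed in Appendix B.

**Lemma 3.4 (Phase Learner).** *Fix a prefix $X_1,\dots,X_{j-1}$ with $X_{j-2}\succ0$, and let phase $j$ have $m$ turns. At step $t=1,\dots,T$, Algorithm 2 plays a continuation $X_j^t\succ0$ of $X_{j-2}$ on $\mathcal H_j$. It then receives any $E^t$ with $0\preceq E^t\preceq BV_j$, which may depend on the plays so far. Its final output $F$ satisfies*

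$$
\operatorname{avg}_t\langle E^t,Z'\rangle\le\langle F,Z\rangle \tag{9}
$$

*whenever $Z'$ on $\mathcal H_j$ continues $Z\succeq0$ on $\mathcal H_{j-2}$, and*

$$
\langle F,X_{j-2}\rangle\le(1+\gamma)^{2m}\operatorname{avg}_t\langle E^t,X_j^t\rangle+2m\gamma. \tag{10}
$$

Algorithm 1 restarts all later learners each time an earlier one takes a step.

> **Algorithm 1.** $\mathrm{Solve}(j;X_1,\dots,X_{j-1})$
>
> 1. If $j=r+1$, return the list containing the single profile $(X_1,\dots,X_r)$, together with $F_{r-1}=P_A$ and $F_r=P_B$.
> 2. Start Algorithm 2 for phase $j$.
> 3. For $t=1,\dots,T$:
>    - Obtain $X_j^t$ from the learner.
>    - Set $(\mathcal E^t,F_{j-1}^t,F_j^t)\gets\mathrm{Solve}(j+1;X_1,\dots,X_{j-1},X_j^t)$.
>    - Give $E^t=\operatorname{clip}_{V_j}(F_j^t)$ to the learner.
> 4. Return the concatenation $\mathcal E$ of the lists $\mathcal E^t$, the learner's output as $F_{j-2}$, and $F_{j-1}=\operatorname{avg}_tF_{j-1}^t$.

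The lists serve the analysis. An implementation keeps only the averages of $X_{r-1}$ and $X_r$ over them.

**Theorem 3.5 (Global Complexity of Algorithm 1).** *Let $(\mathcal E,F_{-1},F_0)=\mathrm{Solve}(1)$. The averages of $X_{r-1}$ and $X_r$ over $\mathcal E$ form an $\epsilon$-equilibrium, and $|F_{-1}-\mathrm{val}|\le\epsilon$. The algorithm uses $O(KT^r)$ operations on matrices of order at most $D$, where $T=O((K/\epsilon)^6\log D)$.*

The operations are linear combinations, products, adjoints, partial traces, tensoring with an identity, and the maps $e^H$, $H^{-1/2}$ and $H_+$. The proof is in Appendix C. Appendix D accounts for finite precision and proves the following.

**Theorem 3.6 (Parallel Complexity).** *There is $\Theta=(K\epsilon^{-1}\log_2 D)^{O(r)}$ with the following property. Given the entries of the referee's operators to $\Theta$ bits, $\mathrm{val}$ can be approximated within $\epsilon$ by a Boolean circuit of depth $\Theta$ and size $D^{O(1)}\Theta$. The circuit can be constructed in space $O(\log(D\Theta))$.*

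*Remark 3.7.* Clipping is what makes the exponent linear in $r$. Without it, the bound on the feedback would grow by a factor of at least $1/\gamma$ from each learner to the one it reports to. The horizons would have to grow accordingly, and our analysis would give an exponent of order $r^2$. That would suffice for constant $r$, but not for the exact characterisation below.

### 3.4. The Round Hierarchy

**Theorem 3.8 (Power of $k$ Rounds).** *For every $k$ as in Section 2,*

$$
\mathsf{RG}[k]=\mathsf{QRG}[k]=\mathsf{QRG}\langle k\rangle=\mathsf{ATISP}\big(n^{O(k)},n^{O(1)}\big).
$$

The proof is in Appendix E. Alternating polynomial time equals PSPACE, and alternating time $t\ge n$ is contained in deterministic space $O(t)$ (Chandra et al., 1981). Hence we obtain the following.

**Corollary 3.9.**

1. *For every constant $k\ge1$, $\mathsf{RG}[k]=\mathsf{QRG}[k]=\mathsf{QRG}\langle k\rangle=\mathsf{PSPACE}$.*
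2. *For every $k$ and every constant integer $c\ge1$, $\mathsf{QRG}[ck]=\mathsf{RG}[k]$.*
3. *$\mathsf{QRG}[k]\subseteq\mathsf{DSPACE}(n^{O(k)})$. Thus polylogarithmically many rounds do not capture EXP, unless EXP is contained in quasipolynomial space.*

*Remark 3.10.* The common notation $\mathsf{RG}(t)$ and $\mathsf{QRG}(t)$ counts one-way transmissions, so $k$ rounds correspond to $t=2k$. In that notation, both classes equal PSPACE for every constant $t\ge2$. Our characterisation does not cover $t=1$, where the referee asks no questions.

## 4. Conclusions and Future Directions

We have characterised refereed games at every number of rounds. Their power is governed by how often the referee changes player, and it is the same for classical and quantum messages. The upper bound combines nested learners with a two-metric clipping of their dual certificates.

We have not optimised the exponent in $T$. It would be useful to know whether, for fixed $r$, the number of matrix operations can be made nearly linear in $1/\epsilon$ while staying polylogarithmic in $D$.

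## Appendix A. Weights and Two-Metric Clipping

Three facts follow directly from (2).

- Every $Z\succeq0$ has the extension $Z\otimes I_{\mathcal Q_v}\otimes I_{\mathcal A_v}/\dim\mathcal A_v$.
- A nonnegative combination of continuations through the same turns continues the same combination of their starting operators.
- If $Y$ continues $Z$ and $L$ acts on the space of $Z$, then $LYL^*$ continues $LZL^*$.

We also use the standard splitting inequality

$$
Y\preceq(1+\gamma)\,LYL^*+B\,(I-L)Y(I-L)^*,\qquad Y\succeq0. \tag{11}
$$

Indeed, the right side minus the left is $GYG^*$ with $G=\gamma^{1/2}L-\gamma^{-1/2}(I-L)$.

*Proof of Lemma 3.1.* Suppose $Z'$ extends $Z$ at turn $v$, in the global numbering, and let $Y$ act on the other player's earlier messages. By (2) and (3),

$$
\langle C_v,Z'\otimes Y\rangle=\langle R_v,Z\otimes I_{\mathcal Q_v}\otimes Y\rangle=\langle C_{v-1},Z\otimes Y\rangle. \tag{12}
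$$

Taking $Y=X_{j-1}$ proves the first claim for the turns $i\ge2$ of phase $j$. It also proves it for $i=j=1$.

Let $e(j)$ be the last turn of phase $j$, with $e(0)=0$. For $2\le j\le r+1$, apply (12) along the extensions leading from $X_{j-3}$ to $X_{j-1}$. For every $Z$ on $\mathcal H_{j-2}$, this gives

$$
\langle C_{e(j-1)},Z\otimes X_{j-1}\rangle=\langle C_{e(j-2)},Z\otimes X_{j-3}\rangle=\langle V_{j-2},Z\rangle. \tag{13}
$$

Together, (12) and (13) prove the first claim for $i=1$. Iterating the claim from the scalar $1$ gives $\langle V_j,X_j\rangle=1$.

Finally, $U_B\preceq C_K$ gives $P_B\preceq V_r$. Likewise, $U_A\preceq C_K$ and (13) with $j=r+1$ give $P_A\preceq V_{r-1}$. Iterating the first claim from $\widehat Z$ back to $Z$ proves (6). ∎

*Proof of Lemma 3.3.* Write $V=V_j$, which is the same for all profiles in $\mathcal E$. Since completions exist, (7) implies $F\succeq0$. Put $H=V^{-1/2}FV^{-1/2}$. The order bounds on $E$ follow from (8) and $(1+\gamma)/\gamma=B$.

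Let $\Pi$ project onto the inactive eigenspaces of $H$, and put $L=V^{-1/2}\Pi V^{1/2}$. Let $\widehat Z$ complete $Z$. Then $L\widehat ZL^*$ completes $LZL^*$, and the same holds with $I-L$ in place of $L$. Apply (11) to $\widehat Z$. Bound the inactive term by (7), and the active term by the average of (6) over $\mathcal E$. This yields

$$
\begin{aligned}
\langle\bar P,\widehat Z\rangle
&\le(1+\gamma)\langle F,LZL^*\rangle+B\,\langle V,(I-L)Z(I-L)^*\rangle\\
&=\big\langle V^{1/2}\big((1+\gamma)\Pi H\Pi+B(I-\Pi)\big)V^{1/2},\,Z\big\rangle\\
&=\langle E,Z\rangle. \qquad ∎
\end{aligned}
$$

## Appendix B. The Phase Learner

Fix phase $j$ and number its turns $1,\dots,m$. Put $Z_0=X_{j-2}$, $\eta=\gamma/(2\Lambda^2)$ and $\kappa=\gamma/(\Lambda D)$. Let $J_i$ be the identity on $\mathcal A_i\otimes\mathcal Q_{i+1}\otimes\dots\otimes\mathcal A_m$, divided by $\dim\mathcal A_i\cdots\dim\mathcal A_m$.

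The learner keeps one density operator $\omega_i$ for each turn. These need not be consistent with one another, so it penalises their inconsistency and repairs them before playing. The step index $t$ is suppressed where possible.

> **Algorithm 2.** Phase learner. For $t=1,\dots,T$:
>
> 1. **Propose.** For $i=1,\dots,m$, let $\omega_i$ be $\exp(\eta\sum_{s<t}M_i^s)$ divided by its trace. Set
> $$Z_i=W_i^{-1/2}\omega_iW_i^{-1/2},\qquad \mu_i=\operatorname{Tr}_{\mathcal A_i}\omega_i,$$
> $$\sigma_i=W_i^{1/2}(Z_{i-1}\otimes I_{\mathcal Q_i})W_i^{1/2},\qquad\Delta_i=(\mu_i-\sigma_i)_+ .$$
> 2. **Penalise.** For each $i$, set $\Pi_i=\Lambda\min\{\Delta_i/\kappa,1\}$ and $E_{i-1}=\operatorname{Tr}_{\mathcal Q_i}(W_i^{1/2}\Pi_iW_i^{1/2})$.
> 3. **Repair.** Set $Y_m=Z_m$. For $i=m,\dots,1$, set
> $$\Gamma_i=\sigma_i^{1/2}(\sigma_i+\Delta_i)^{-1/2},\qquad L_i=W_i^{-1/2}\Gamma_iW_i^{1/2},$$
> $$N_i=Z_{i-1}\otimes I_{\mathcal Q_i}-\frac{L_i(\operatorname{Tr}_{\mathcal A_i}Z_i)L_i^*}{1+\gamma},\qquad Y_{i-1}=\frac{L_iY_iL_i^*}{1+\gamma}+N_i\otimes J_i .$$
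> 4. **Play** $X_j^t=Y_0$ and receive $E_m=E^t$. For each $i$, set $M_i^t=W_i^{-1/2}E_iW_i^{-1/2}-\Pi_i\otimes I_{\mathcal A_i}$.
>
> **Output** $F=\operatorname{avg}_tE_0+(\sum_ic_i)\widehat W_0$, where $c_i=\gamma+\operatorname{avg}_t\langle M_i,\omega_i\rangle$.

All $Z_i$, and hence all $\sigma_i$, are positive definite, so the inverses exist. The operator $\Gamma_i$ comes from the smoothing argument of Datta and Renner (2009).

**Lemma B.1 (Repair).** *The operator $Y_0$ continues $Z_0$ and satisfies $Y_0\succeq B^{-1}Z_0\otimes I_{\mathcal Q_1}\otimes J_1$. Moreover,*

$$
\langle E_m,Z_m\rangle\le(1+\gamma)^{2m}\langle E_m,Y_0\rangle+\Lambda\sum_{i=1}^m\operatorname{Tr}\Delta_i. \tag{14}
$$

*Proof.* Since $\mu_i\preceq\sigma_i+\Delta_i$, we have $\Gamma_i\mu_i\Gamma_i^*\preceq\sigma_i$. Conjugating by $W_i^{-1/2}$ gives $L_i(\operatorname{Tr}_{\mathcal A_i}Z_i)L_i^*\preceq Z_{i-1}\otimes I$. Therefore $N_i\succeq B^{-1}Z_{i-1}\otimes I$.

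Suppose that $Y_i$ continues $Z_i$, as it does for $i=m$. Then $Y_{i-1}$ continues

$$
\frac{L_iZ_iL_i^*}{1+\gamma}+N_i\otimes\frac{I_{\mathcal A_i}}{\dim\mathcal A_i}.
$$

By the definition of $N_i$, this operator extends $Z_{i-1}$. Induction shows that $Y_0$ continues $Z_0$, and $Y_0\succeq N_1\otimes J_1$ gives the lower bound.

Next, use $E_m\preceq B\widehat W_m$ and Lemma 3.1 to obtain

$$
\begin{aligned}
\langle E_m,(I-L_i)Y_i(I-L_i)^*\rangle
&\le B\,\langle\widehat W_i,(I-L_i)Z_i(I-L_i)^*\rangle\\
&=B\operatorname{Tr}\big((I-\Gamma_i)\mu_i(I-\Gamma_i)^*\big)\\
&\le B\,\|(\sigma_i+\Delta_i)^{1/2}-\sigma_i^{1/2}\|_F^2\\
&\le B\operatorname{Tr}\Delta_i .
\end{aligned}
$$

The third line uses $\mu_i\preceq\sigma_i+\Delta_i$. For the fourth, expand the square and use $(\sigma_i+\Delta_i)^{1/2}\succeq\sigma_i^{1/2}$.

Now (11) and $L_iY_iL_i^*\preceq(1+\gamma)Y_{i-1}$ give

$$
\langle E_m,Y_i\rangle\le(1+\gamma)^2\langle E_m,Y_{i-1}\rangle+B^2\operatorname{Tr}\Delta_i .
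$$

Iterating, and using $(1+\gamma)^{2m}\le2$, proves (14). ∎

*Proof of Lemma 3.4.* The plays are positive definite continuations by Lemma B.1. If $Z'$ extends $Z$ at turn $i$, then

$$
\langle\Pi_i\otimes I,W_i^{1/2}Z'W_i^{1/2}\rangle=\langle\Pi_i,W_i^{1/2}(Z\otimes I)W_i^{1/2}\rangle=\langle E_{i-1},Z\rangle. \tag{15}
$$

As $0\preceq\Pi_i\preceq\Lambda I$, (15) and Lemma 3.1 imply $0\preceq E_{i-1}\preceq\Lambda\widehat W_{i-1}$. The same bound holds for $E_m$ by assumption. Hence $\|M_i\|\le\Lambda$.

We recall the multiplicative weights estimate. Let $\Phi_t=\operatorname{Tr}\exp(\eta\sum_{s\le t}M_i^s)$. The Golden–Thompson inequality $\operatorname{Tr}e^{G+H}\le\operatorname{Tr}(e^Ge^H)$ for Hermitian $G,H$, together with $e^x\le1+x+x^2$ on $[-1,1]$, gives

$$
\Phi_t\le\Phi_{t-1}\exp\big(\eta\langle M_i^t,\omega_i^t\rangle+\eta^2\Lambda^2\big).
$$

We have $\Phi_0\le D$ and $\Phi_T\ge\exp(\eta\lambda_{\max}(\sum_tM_i^t))$. By (4), $\eta\Lambda^2+\ln D/(\eta T)\le\gamma$. It follows that

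$$
\operatorname{avg}_tM_i\preceq c_iI. \tag{16}
$$

To prove (9), let $Z_0',\dots,Z_m'$ be any chain of extensions. By (15), the following sum telescopes:

$$
\sum_i\langle M_i,W_i^{1/2}Z_i'W_i^{1/2}\rangle=\langle E_m,Z_m'\rangle-\langle E_0,Z_0'\rangle .
$$

Each $W_i^{1/2}Z_i'W_i^{1/2}$ is positive semidefinite and, by Lemma 3.1, has trace $\langle\widehat W_0,Z_0'\rangle$. Averaging over $t$ and applying (16) gives (9).

To prove (10), note that $\langle E_{i-1},Z_{i-1}\rangle=\langle\Pi_i,\sigma_i\rangle$. Therefore

$$
\langle E_0,Z_0\rangle+\sum_i\langle M_i,\omega_i\rangle=\langle E_m,Z_m\rangle-\sum_i\langle\Pi_i,\mu_i-\sigma_i\rangle. \tag{17}
$$

For $x\ge0$ we have $x\min\{x/\kappa,1\}\ge x-\kappa$. Summing over the positive eigenvalues of $\mu_i-\sigma_i$ gives

$$
\langle\Pi_i,\mu_i-\sigma_i\rangle\ge\Lambda\operatorname{Tr}\Delta_i-\gamma .
$$

By (14), the right side of (17) is thus at most $(1+\gamma)^{2m}\langle E_m,Y_0\rangle+m\gamma$. Since $\langle\widehat W_0,Z_0\rangle=1$, the average over $t$ of the left side is $\langle F,Z_0\rangle-m\gamma$. This proves (10). ∎

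## Appendix C. Global Convergence

Let $\lambda_j$ be $10\gamma$ times the number of turns in phases $j,\dots,r$. Then $\lambda_{r+1}=0$ and $\lambda_j\le10K\gamma<1$.

**Lemma C.1 (Certificate Invariant).** *On a positive definite prefix, $\mathrm{Solve}(j;\cdot)$ returns a list $\mathcal E$ of $T^{r+1-j}$ profiles with that prefix. The operators $F_{j-2}$ and $F_{j-1}$ are $\lambda_j$-certificates on $\mathcal E$ for phases $j-2$ and $j-1$.*

*Proof.* We use downward induction on $j$. For $j=r+1$, an operator on $\mathcal H_{r-1}$ or $\mathcal H_r$ is its own completion. The payoff operators are therefore $0$-certificates.

Let $j\le r$, and let phase $j$ have $m$ turns. By induction and Lemma 3.3, each $E^t$ is valid for $\mathcal E^t$ and satisfies $0\preceq E^t\preceq BV_j$. Thus Lemma 3.4 applies.

The lists $\mathcal E^t$ have equal length and share $X_{j-1}$. Averaging the two conditions of Definition 3.2 shows that $F_{j-1}$ is a $\lambda_{j+1}$-certificate on $\mathcal E$, and hence a $\lambda_j$-certificate.

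It remains to treat $F_{j-2}$. Let $\bar P^t$ and $\bar u^t$ be the averages over $\mathcal E^t$ for the owner of phase $j$, and let $\bar P$ and $\bar u$ be those over $\mathcal E$. Take any $Z\succeq0$ on $\mathcal H_{j-2}$ and any completion $\widehat Z$. Let $Z'$ be the intermediate operator on $\mathcal H_j$. Validity of the $E^t$ and (9) give

$$
\langle\bar P,\widehat Z\rangle=\operatorname{avg}_t\langle\bar P^t,\widehat Z\rangle\le\operatorname{avg}_t\langle E^t,Z'\rangle\le\langle F_{j-2},Z\rangle .
$$

So $F_{j-2}$ is valid. By Lemma 3.3 and induction, $\langle E^t,X_j^t\rangle\le(1+\gamma)(\bar u^t+\lambda_{j+1})$. Hence (10) gives

$$
\langle F_{j-2},X_{j-2}\rangle\le(1+\gamma)^{2m+1}(\bar u+\lambda_{j+1})+2m\gamma .
$$

Since $m\gamma\le1/21$, we have $(1+\gamma)^{2m+1}\le e^{3m\gamma}\le1+4m\gamma$. Also $\bar u+\lambda_{j+1}\le2$. The right side is therefore at most $\bar u+\lambda_{j+1}+10m\gamma=\bar u+\lambda_j$. ∎

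*Proof of Theorem 3.5.* Let $\bar S_A,\bar S_B$ be the averaged strategies. Let $\bar u_A,\bar u_B$ be the average winning probabilities over $\mathcal E$, so that $\bar u_A+\bar u_B=1$. In the modified game, Lemma C.1 with $j=1$ gives

$$
\max_{S_A}u(S_A,\bar S_B)\le F_{-1}\le\bar u_A+10K\gamma,
$$

$$
1-\min_{S_B}u(\bar S_A,S_B)\le F_0\le\bar u_B+10K\gamma .
$$

Adding these bounds shows that the duality gap is at most $20K\gamma$. The value lies in $[1-F_0,F_{-1}]$, an interval of length at most $20K\gamma$. Returning to the original referee adds at most $\gamma$ to either error, and $21K\gamma\le\epsilon$.

The loop for phase $j$ is executed $T^j$ times in total. Using running sums, each execution needs $O(K)$ operations apart from its recursive call. The total is $O(KT^r)$. ∎

## Appendix D. Parallel Complexity

Algorithm 1 has no data-dependent branches, and all its operations are Lipschitz on the relevant range. We can therefore approximate its exact run directly.

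**Lemma D.1 (Matrix Functions).** *Let $M\ge2$ be a power of two, let $b\ge\log_2(MD)$, and let $H$ be Hermitian of order at most $D$. Each of the following can be computed to Frobenius error $2^{-b}$ by $O(b)$ matrix products and linear combinations, using $O(b^2)$ bits per entry:*

1. *$e^H$, if $\|H\|\le2\log_2M$;*
2. *$H_+$, if $\|H\|\le2M$;*
3. *$H^{-1/2}$, if $I/(2M)\preceq H\preceq2MI$.*

*Proof.* For the exponential, take $O(b)$ terms of the Taylor series.

For the other two, use the Newton–Schulz map $\nu(y)=y(3-y^2)/2$. It is odd and maps $[0,1]$ into itself. On $[0,1/2]$ it satisfies $\nu(y)\ge11y/8$, and on $[1/2,1]$ it satisfies $1-\nu(y)\le5(1-y)/8$. Thus $O(b)$ iterations bring every $y\in[2^{-5b},1]$ within $2^{-5b}$ of $1$.

Apply these iterations to $H/(2M)$, obtaining $G$. Then $H(I+G)/2$ approximates $H_+$, with error at most $2^{-3b}$ in each eigenvalue. This includes the eigenvalues of $H$ smaller than $2^{-3b}$ in magnitude, for which convergence is not needed.

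For the inverse square root, start from $G=I/(2M)$ and iterate $G\gets G(3I-HG^2)/2$. The eigenvalues of $H^{1/2}G$ start in $[(2M)^{-3/2},1]$ and follow $\nu$.

In all three computations the intermediate norms are $2^{O(b)}$. Each of the $O(b)$ operations therefore amplifies errors by at most $2^{O(b)}$, so $O(b^2)$ bits suffice. ∎

*Proof of Theorem 3.6.* Run Algorithm 1 with accuracy $\epsilon/2$. It is a straight-line program with $N=O(KT^r)$ of the operations listed after Theorem 3.5. Here we use $H^{1/2}=HH^{-1/2}$, $x^{-1}=(x^{-1/2})^2$ and $\min\{H,c\}=H-(H-cI)_+$.

We first bound the exact run. By (2) and (3), $\operatorname{Tr}X_j\le D$ and $\operatorname{Tr}R_v\le D$. Hence $(\gamma/D)I\preceq W_i\preceq D^2I$. Every exponent has norm at most $\eta\Lambda T\le T$, so for $i\ge1$,

$$
e^{-2T}D^{-3}I\preceq Z_i,\qquad \operatorname{Tr}Z_i\le D/\gamma .
$$

Lemma B.1 gives $X_j\succeq B^{-r}D^{-1}I$. These estimates bound $\sigma_i$ above and below. Since $Y_i$ continues $Z_i$, we have $\|Y_i\|\le D^2/\gamma$. The learner's outputs have norm at most $(K+1)(\Lambda+1)D^2$. Every other matrix is a running sum of such quantities or is formed from boundedly many of them.

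Consequently there is a power of two $M\ge1/\epsilon$, with $\log M=O(T+K\log B)$, such that in the exact run:

- all matrices and scalars have norm at most $M$;
- all arguments of inverse square roots are at least $I/M$;
- all exponents have norm at most $\log_2M$.

In the approximate run, replace the argument of each spectral function by its Hermitian part. Suppose $f$ is $c$-Lipschitz on an interval containing the spectra of $H$ and $H'$. Expanding in their eigenbases $(x_a)$ and $(x_{a'}')$ gives

$$
\|f(H)-f(H')\|_F^2=\sum_{a,a'}|f(\lambda_a)-f(\lambda_{a'}')|^2\,|x_a^*x_{a'}'|^2\le c^2\|H-H'\|_F^2 .
$$

Thus, while errors remain below $1/(2M)$, each operation amplifies them by at most $(MD)^{O(1)}$. Choose $b=O(N\log(MD))$ with a sufficiently large constant. Read the input and perform every operation to error $2^{-b}$. By induction, all errors stay below $1/(2M)\le\epsilon/2$.

By Lemma D.1, this takes $O(Nb)$ elementary matrix operations on $O(b^2)$-bit entries. Each has a logspace-uniform circuit of size $(Db)^{O(1)}$ and depth $O(\log^2(Db))$. An operation is addressed by $r$ loop counters and boundedly many local indices, so the whole circuit is constructible in logarithmic space. Substituting $N$ and $b$ gives the stated bounds. ∎

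## Appendix E. The Round Hierarchy

We begin with the known protocol. It combines the linearisation of Shen (1992), the hidden-point test of Feige and Kilian (1997), and multiway search as in Kol and Raz (2014).

**Lemma E.1 (Matching Protocol).** $\mathsf{ATISP}(n^{O(k)},n^{O(1)})\subseteq\mathsf{RG}[k]$.

*Proof.* Let the machine use polynomial space and halt on every branch within $n^{ck}$ steps. We may assume that every configuration has two successors, and that halting configurations are their own successors.

*Arithmetisation.* Encode configurations by $\ell=n^{O(1)}$ bits, and let $z_0$ be the initial one. The bits of the two successor maps, the predicate "existential", and the predicate "accepting" have polynomial-time constructible formulas of some polynomial size $h$. Arithmetise them as polynomials $f_0,f_1,e,p_0$ of degree at most $h$.

Starting from $p_0$, repeat the following $\ell+1$ transformations. First, for each variable in turn, replace the current polynomial $p$ by $(1-z_i)\,p|_{z_i=0}+z_i\,p|_{z_i=1}$. Then, writing $y_0=p\circ f_0$ and $y_1=p\circ f_1$, replace $p$ by

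$$
e\,(y_0+y_1-y_0y_1)+(1-e)\,y_0y_1 .
$$

The first $\ell$ transformations make $p$ multilinear without raising its degree or changing its Boolean values. The last evaluates one further step of the machine. We obtain polynomials $p_0,p_1,\dots$ of degree at most $d=(2\ell+1)h$. Each value $p_t(z)$ is computable in polynomial time from the values of $p_{t-1}$ at two efficiently computable points, $g_t^0(z)$ and $g_t^1(z)$.

Put $q=(\ell+1)n^c$ and $N=q^k$. Then $p_N(z_0)$ is $1$ if the machine accepts and $0$ otherwise. Work over a prime field $\mathbb F$ of polynomial size greater than $9dqk+3$.

*Questions.* For $0<t<N$, let $a_t,b_t\in\mathbb F^\ell$ and $s_t,s_t'\in\mathbb F\setminus\{0,1,2\}$ be independent and uniform. The referee samples them only when needed. Put $a_N=b_N=z_0$. Let $\alpha_t,\beta_t:\mathbb F\to\mathbb F^\ell$ be the curves of degree at most three with

$$
\alpha_t(0)=g_{t+1}^0(a_{t+1}),\quad\alpha_t(1)=g_{t+1}^1(a_{t+1}),\quad\alpha_t(2)=a_t,\quad\alpha_t(s_t)=b_t,
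$$

$$
\beta_t(0)=g_{t+1}^0(b_{t+1}),\quad\beta_t(1)=g_{t+1}^1(b_{t+1}),\quad\beta_t(2)=b_t,\quad\beta_t(s_t')=a_t.
$$

To query layer $t$, the referee sends $(t,\alpha_t)$ to Alice and $(t,\beta_t)$ to Bob. They return polynomials of degree at most $3d$, purportedly $p_t\circ\alpha_t$ and $p_t\circ\beta_t$. A malformed answer is read as zero.

Each answer implies a claim about both $p_t(a_t)$ and $p_t(b_t)$. The layer is *disputed* if the players differ on either value. Layer $0$ is undisputed by convention. Layer $N$ is disputed, with Alice claiming the value $1$ and Bob the value $0$.

*Search.* Start with the interval $[0,N]$. In each round, divide the current interval into $q$ equal parts and query the $q-1$ interior division points. Keep the first part whose left end is undisputed and whose right end is disputed. After $k$ rounds the interval is $[t,t+1]$.

The referee computes $p_{t+1}(a_{t+1})$ from Alice's answer at layer $t$, and $p_{t+1}(b_{t+1})$ from Bob's. If $t=0$, it evaluates $p_0$ itself instead. Alice wins exactly when both of her claims at layer $t+1$ match these values.

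*Correctness.* Suppose the machine rejects and Bob answers truthfully. Fix Alice's strategy and coins. Conditional on all $a_t$ and $s_t$, the curves $\alpha_t$ are independent and uniform subject to their prescribed values at $0,1,2$, because the $b_t$ are independent and uniform. Hence the family $(\alpha_t)$ is independent of $(s_t)$.

Consider an ideal run with the same randomness, in which a queried layer is marked disputed exactly when Alice's polynomial is false. Her transcript in this run is determined by $(\alpha_t)$. A false polynomial agrees with the true one in at most $3d$ places. So the probability that any of her false polynomials is correct at its hidden point $s_t$ is at most

$$
\frac{3dqk}{|\mathbb F|-3}\le\frac13 .
$$

Outside this event, induction on the rounds shows that the real and ideal runs coincide. Then either $t=0$ or both answers at layer $t$ are true, so the referee's two computed values are correct. Bob's claims at the disputed layer $t+1$ are true, so one of Alice's is false and she loses.

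If the machine accepts, let Alice answer truthfully and exchange the roles in this argument. With probability at least $2/3$, the computed values are correct and match her claims. ∎

*Proof of Theorem 3.8.* A quantum referee can measure every message and simulate a classical one. Against such a referee, each player's behaviour is that of a classical randomised strategy. Hence $\mathsf{RG}[k]\subseteq\mathsf{QRG}[k]$.

A round can be serialised by holding Bob's question until Alice has answered. This changes neither the strategies nor the payoffs, so $\mathsf{QRG}[k]\subseteq\mathsf{QRG}\langle k\rangle$. By Lemma E.1, it remains to prove $\mathsf{QRG}\langle k\rangle\subseteq\mathsf{ATISP}(n^{O(k)},n^{O(1)})$.

Fix an input of length $n$. Then $K$ and $\log D$ are polynomial in $n$, and $r\le2k+2$. The Choi operators $U_A,U_B$ are obtained from the referee's gates by polynomially many products, index permutations and partial traces of matrices of order $2^{n^{O(1)}}$. The $R_v$ follow by partial traces from (3). All these operators can therefore be computed to $n^{O(k)}$ bits in depth $n^{O(k)}$ and size $2^{n^{O(1)}}$.

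Compose this computation with Theorem 3.6 for $\epsilon=1/10$, and compare the result with $1/2$. The resulting circuit decides the input. It has depth $n^{O(k)}$ and size $2^{n^{O(1)}}$, and its description is computable from the input in polynomial space.

An alternating machine evaluates this circuit from the output downwards, storing one gate name and its claimed value. It guesses the gate's type and predecessors, and verifies the guess on a separate universal branch. The verification takes alternating polynomial time, since that equals PSPACE. The machine then moves to a predecessor, existentially or universally as the gate type and claimed value require. It uses polynomial space and time $n^{O(k)}$. ∎
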